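\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,booktabs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}

\title{Terminal Fano varieties in doubly exponential characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wild quotient singularities show that the varieties of the minimal model
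program can behave pathologically in characteristic quadratic in the
dimension. We show that other basic pathologies persist up to doubly
exponential characteristic. For every prime \(p\geq 5\), we construct a
terminal Fano variety of dimension \(O(\log\log p)\) in characteristic
\(p\) which is not separably uniruled. We also construct a terminal Mori
fiber space of dimension \(O(\log\log p)\) none of whose closed fibers is
log canonical. As an application, we obtain canonical hypersurface
singularities of dimension \(O(\log\log p)\) on which the logarithmic
extension theorem for differential forms fails.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the following question: how large must the
characteristic \(p\) be, compared with the dimension \(n\), for the
varieties of the minimal model program to behave as in characteristic
zero?

In dimension three, some of the answers are small numbers. Klt
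singularities are Cohen--Macaulay for large \(p\) by Hacon--Witaszek
\cite{HW}, and in fact for \(p>5\) by Arvidsson--Bernasconi--Lacini
\cite{ABL}. General fibers of terminal Mori fiber spaces are smooth for
\(p\geq 11\) by Patakfalvi--Waldron \cite{PW}.

In higher dimensions, lower bounds come from examples. Koll\'ar's
inseparable covers of \(\PP^n\) give singular Fano varieties which are not
separably uniruled, with \(p\leq n+1\) (\cite{Kol95},
\cite[Section~V.5]{Kol96}). Totaro's smooth Fano varieties violating
Kodaira vanishing have dimension about \(2p\) \cite{Tot}. The wild McKay
correspondence reaches further. Yasuda \cite{Yas14,Yas19} used it to show
that the quotient of \(\A^n\) by \(\Z/p\Z\), acting by one Jordan block,
is terminal but not Cohen--Macaulay if \(4\leq n\leq p<n(n-1)/2\).
Tanno--Yasuda \cite{TY} treated \(\Z/p^2\Z\), for which the corresponding
quotients are terminal only from dimension \(2p+1\) on. In all these
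series, \(p\) is at most quadratic in \(n\).

We show that, for two basic properties of Fano varieties, no polynomial or
exponential bound can suffice. Let \(k\) be an algebraically closed field
of characteristic \(p\geq 5\), and put
\[
  \ell(p)\coloneqq\lceil\log_2\log_2 p\rceil .
\]
Recall that an \(n\)-dimensional variety \(X\) is \emph{separably
uniruled} if there is a dominant separable rational map
\(M\times\PP^1\dashrightarrow X\) with \(\dim M=n-1\). In characteristic
zero, every Fano variety has this property.

\begin{theorem}[Theorem~\ref{thm:fano}]\label{thm:A}
For every prime \(p\geq 5\), there exists a \(\Q\)-factorial terminal Fano
variety \(X\) over \(k\), of Picard number one and dimension
\(n\leq 2\ell(p)+7\), which is not separably uniruled. Moreover, every
smooth variety birational to \(X\) has a nonzero regular \((n-1)\)-form.
\end{theorem}

In characteristic zero, the general fiber of a morphism from a terminal
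variety is terminal. The next theorem contrasts with this fact and with
the result of \cite{PW} recalled above.

\begin{theorem}[Theorem~\ref{thm:mfs}]\label{thm:B}
For every prime \(p\geq 5\), there exists a terminal Mori fiber space
\(X\to\A^2_k\) of relative dimension \(n\leq 2\ell(p)\) such that every
closed fiber is a normal Fano variety which is not log canonical.
Furthermore, for every \(n\geq 4\), such a Mori fiber space of relative
dimension \(n\) exists in some characteristic \(p>2^{2^{n-2}}\).
\end{theorem}

For instance, there are examples of relative dimension four in
characteristic \(83\), and of relative dimension six in characteristics
above six million (Example~\ref{ex:table}).

In characteristic zero, a differential form on the smooth locus of a klt
variety is regular along every divisor over the variety
\cite[Theorem~1.4]{GKKP}. Graf \cite{Graf} showed that even the weaker
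statement allowing logarithmic poles can fail in positive characteristic.
The cone over the variety in Theorem~\ref{thm:A} gives the following.

\begin{corollary}[Corollary~\ref{cor:cone}]\label{cor:C}
For every prime \(p\geq 5\), there exists a factorial canonical
hypersurface singularity of dimension at most \(2\ell(p)+8\), together
with a differential form on its smooth locus which has a pole of order
three along an exceptional divisor.
\end{corollary}

We should say what is not proved here. Our varieties are Cohen--Macaulay,
so we do not improve Yasuda's quadratic bound for klt singularities that
are not Cohen--Macaulay. We also give no upper bound on the
characteristics in which the above phenomena occur.

The constructions build on several earlier ideas. The differential form in
Theorem~\ref{thm:A}, and its use against separable uniruledness, are due
to Koll\'ar \cite{Kol95}. Okada \cite{Oka} applied this method to weighted
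hypersurfaces. Our weights come from Sylvester's sequence, which
Esser--Totaro--Wang \cite{ETW} used to construct complex varieties of
doubly exponentially small volume. The initial terms \(2,3,7\) of this
sequence also underlie an example in characteristic \(41\) in the theory
of quasi-\(F\)-splittings \cite{KTTWYY}. The proof of Theorem~\ref{thm:B}
uses a smooth family with nonreduced fibers, like the wild conic bundles
of Mori--Saito \cite{MS}, where ``smooth'' refers to the total space.

The mechanism is as follows. Suppose that \(\sum_i 1/e_i=1-1/N\). Then a
Fano hypersurface whose equation contains \(\sum_i x_i^{e_i}\) can have
degree about \(N\) in a few remaining variables. This leaves room for
\(p\)-th powers with \(p\) about \(N\), while only \(O(\log\log N)\)
variables \(x_i\) are needed. The work lies in choosing the equation so
that the singularities are terminal and, for Theorem~\ref{thm:A}, so that
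all tensor powers of Koll\'ar's form extend across them. We verify both
conditions directly on valuations, so that no resolution of singularities
is needed.

The paper is organized as follows. In Section~\ref{sec:wh}, we choose the
exponents and give a lower bound for discrepancies of weighted
hypersurfaces. In Section~\ref{sec:fano}, we prove Theorem~\ref{thm:A} and
Corollary~\ref{cor:C}. In Section~\ref{sec:mfs}, we prove
Theorem~\ref{thm:B}.

\subsection*{Notation and convention}
Varieties and differential forms are over \(k\). A \emph{Fano variety} is
a normal projective variety whose anticanonical divisor is \(\Q\)-Cartier
and ample. The \emph{log discrepancy} of a divisor is its discrepancy plus
one. A normal \(\Q\)-Gorenstein variety is \emph{terminal} (resp.\
\emph{canonical}, \emph{log canonical}) if every exceptional divisor over
it has log discrepancy \(>1\) (resp.\ \(\geq 1\), \(\geq 0\)). A
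\emph{terminal Mori fiber space} is a projective morphism
\(\pi\colon X\to S\) of relative Picard number one such that \(X\) is
\(\Q\)-factorial and terminal, \(-K_X\) is \(\pi\)-ample,
\(\pi_*\mathcal O_X=\mathcal O_S\) and \(\dim S<\dim X\). We write \(F_z\)
for \(\partial F/\partial z\), and \(\iota_\xi\) for contraction with a
vector field \(\xi\).

\section{Weighted hypersurfaces}\label{sec:wh}

\subsection{Sums of unit fractions}

\begin{definition}
A \emph{system of length \(m\)} is a tuple \((N;e_1,\dots,e_m)\) of
positive integers such that every \(e_i\) divides \(N\) and
\[
  \frac1{e_1}+\dots+\frac1{e_m}=1-\frac1N .
\]
\end{definition}

There is a system of length zero with \(N=1\). We can lengthen a system by
one in two ways:
\begin{itemize}
\item append \(2N\), and replace \(N\) by \(2N\);
\item append \(N+1\), and replace \(N\) by \(N(N+1)\).
\end{itemize}
Repeating the second operation gives the \emph{Sylvester systems}
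\((N_m;2,3,7,43,\dots)\), where \(N_0=1\) and \(N_{m+1}=N_m(N_m+1)\).
Since \(N_1=2\), we have \(N_m\geq 2^{2^{m-1}}\) for \(m\geq 1\).

\begin{lemma}\label{lem:systems}
Let \(p\geq 5\) be a prime.
\begin{enumerate}
\item There is a system with \(p\nmid N\), \(N>3p\) and
  \(2\leq m\leq\ell(p)+3\).
\item There is a system with \(N<p<2N\) and \(3\leq m\leq 2\ell(p)-1\).
\end{enumerate}
\end{lemma}

\begin{proof}
(1). Let \(j\) be the least integer with \(N_j\geq p-1\). Then
\(j\leq\ell(p)+1\). The number \(N_j\) is the product of the \(N_i+1\) for
\(i<j\), and these factors are less than \(p\). Hence \(p\nmid N_j\).
Applying the first operation twice, we get a system of length \(j+2\) with
\(N=4N_j\geq 4p-4>3p\).

(2). We claim that, for every integer \(j\geq 1\) and real number \(b\)
with \(1<b\leq 2^{2^j}\), there is a system of length at most \(2j-1\)
with \(b/2\leq N<b\). If \(b\leq 4\), take \(N=1\) or \(N=2\). If \(b>4\),
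then \(j\geq 2\). By induction on \(j\), the claim holds for
\(b'=\sqrt b-1/2\), with some \(N'\) and length at most \(2j-3\). Put
\(N''=N'(N'+1)\). Then
\[
  \frac b4<\frac{b'(b'+2)}4\leq N''<b'(b'+1)<b .
\]
Thus \(N''\) or \(2N''\) lies in \([b/2,b)\), which proves the claim.

Taking \(b=p\) gives \(N<p<2N\) and \(m\leq 2\ell(p)-1\). A sum of at most
two unit fractions which is less than \(1\) is at most \(5/6\). So if
\(p\geq 13\), then \(N\geq 7\) forces \(m\geq 3\). For \(p=5,7\) we use
\((4;4,4,4)\), and for \(p=11\) we use \((6;3,3,6)\). For these three
primes, \(\ell(p)=2\).
\end{proof}

\subsection{Logarithmic orders of forms}

Let \(E\) be a prime divisor on a normal variety \(Y\). Put \(L=k(Y)\) and
\(v=\ord_E\), and let \(\varpi\) be a uniformizer. As \(k\) is perfect,
both \(Y\) and \(E\) are smooth at the generic point of \(E\). Let
\(\Lambda^q\) be the stalk of \(\Omega^q_Y(\log E)\) at that point.

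\begin{definition}
The \emph{logarithmic order} of \(\theta\in\Omega^q_{L/k}\) is
\[
  \lambda(\theta)\coloneqq\sup\{j\in\Z\mid\theta\in\varpi^j\Lambda^q\}.
\]
\end{definition}

For \(g\in L^\times\) we have \(dg/g\in\Lambda^1\). Hence
\begin{equation}\label{eq:rules}
\begin{gathered}
  \lambda(g\theta)=v(g)+\lambda(\theta),\qquad \lambda(dg)\geq v(g),\\
  \lambda(\theta\wedge\theta')\geq\lambda(\theta)+\lambda(\theta'),\qquad
  \lambda(\theta+\theta')\geq\min\{\lambda(\theta),\lambda(\theta')\}.
\end{gathered}
\end{equation}
A form which is regular along \(E\) has \(\lambda\geq 0\), and a form with
\(\lambda\geq 1\) is regular along \(E\). For a form of top degree,
\(\lambda=\ord_E+1\).

\subsection{Discrepancies}\label{sec:setup}

Let \(A\) be either \(k\) or \(k[\alpha,\beta]\), and accordingly put
\(\sigma=1\) or \(\sigma=d\alpha\wedge d\beta\). Put \(S=\Spec A\). Let
\(\mathcal V\) be a finite set of variables with positive integer weights,
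containing a variable \(y\) of weight one. Let \(F\in A[\mathcal V]\) be
weighted homogeneous of degree \(D\), where
\[
  \sum_{z\in\mathcal V}\wt z=D+1 .
\]
We put
\[
  R=A[\mathcal V]/(F),\qquad \widehat X=\Spec R,\qquad X=\Proj R .
\]
Let \(Z\subset X\) be the common zero locus of the variables of weight
one. In this subsection we assume that \(R\) is a normal domain and that
\(Z\) has codimension at least two.

The residue form \(\widehat\omega\) generates the canonical sheaf of
\(\widehat X\). For a variable \(z_0\) with \(F_{z_0}\neq 0\) in \(R\), it
is given by
\begin{equation}\label{eq:residue}
  \widehat\omega=\pm\frac1{F_{z_0}}
  \Bigl(\bigwedge_{z\neq z_0}dz\Bigr)\wedge\sigma .
\end{equation}
Let \(\xi=\sum_z(\wt z)\,z\,\partial_z\) be the Euler vector field, and
put \(\omega\coloneqq\iota_\xi\widehat\omega\). Both \(\widehat\omega\)
and \(\omega\) have weight one.

Let \(w\) be a variable of weight one. The chart \(X_w=\{w\neq 0\}\) is
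the affine hypersurface \(F|_{w=1}=0\), and its preimage in \(\widehat X\)
is \(X_w\times\Gm\). If \(\omega_w\) denotes the residue form of \(X_w\),
then \(\widehat\omega=\pm\,dw\wedge\omega_w\), so
\(\omega=\pm\,w\,\omega_w\). Let \(H\) be the Weil divisor defined by
\(y/w\) on each \(X_w\).

\begin{lemma}\label{lem:index}
The divisor of \(\omega/y\) is \(-H\), and \(H\) is \(\Q\)-Cartier and
ample over \(S\). If \(R\) is a UFD, then \(X\) is \(\Q\)-factorial and
has Picard number one over \(S\).
\end{lemma}

\begin{proof}
The charts \(X_w\) cover \(X\) in codimension one, and
\(\omega/y=\pm(w/y)\,\omega_w\). For any variable \(z\), the divisor
\((\wt z)H\) is defined on \(\{z\neq 0\}\) by \(y^{\wt z}/z\). Hence
\(\mathcal O_X(cH)\cong\mathcal O_X(c)\) is an ample line bundle for
sufficiently divisible \(c\). If \(R\) is a UFD, then every prime divisor
of \(X\) is cut out by a homogeneous element of \(R\). It is therefore
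linearly equivalent to a multiple of \(H\).
\end{proof}

\begin{notation}\label{not:val}
Let \(L\) be a finitely generated extension of \(k(X)\), and let \(v\) be
a divisorial valuation of \(L\) having a center on \(X\). Lift
\(\Spec L\to X\) to \(\widehat X\), so that the variables become elements
of \(L\). We put
\[
  \mu\coloneqq\min_{z\in\mathcal V}\frac{v(z)}{\wt z}.
\]
For a homogeneous rational function \(g\) on \(\widehat X\), and a
homogeneous form \(\theta\) with \(\iota_\xi\theta=0\), we put
\[
  v'(g)\coloneqq v(g)-\mu\wt g,\qquad
  \lambda'(\theta)\coloneqq\lambda(\theta)-\mu\wt\theta .
\]
These numbers do not depend on the lift, because \(g/y^{\wt g}\) and
\(\theta/y^{\wt\theta}\) descend to \(X\). For every variable \(z\) we
have \(v'(z)\geq 0\), with strict inequality if and only if \(z\) vanishes
on the center of \(v\).
\end{notation}

\begin{lemma}\label{lem:discrep}
With the notation above, for every variable \(z_0\) with
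\(z_0F_{z_0}\neq 0\) in \(R\), we have
\begin{equation}\label{eq:omega}
  \lambda'(\omega)\geq\sum_{z\in\mathcal V}v'(z)-v'(z_0F_{z_0}).
\end{equation}
If \(L=k(X)\), then \(\lambda'(\omega)\) is the log discrepancy of \(v\).
\end{lemma}

\begin{proof}
By \eqref{eq:residue}, \(\omega\) is the product of
\(\prod_z z/(z_0F_{z_0})\), the form \(\sigma\), and an integral linear
combination of wedge products of the forms \(dz/z\). Since \(v\) has a
center on \(X\), we have \(\lambda(\sigma)\geq 0\). Now \eqref{eq:omega}
follows from \eqref{eq:rules}.

For the second assertion, choose a variable \(z\) with \(v'(z)=0\). The
local equation \(y^{\wt z}/z\) shows that the pullback of \(H\) has order
\(v(y)-\mu\) at \(v\). By Lemma~\ref{lem:index}, the log discrepancy is
\(\lambda(\omega/y)+v(y)-\mu=\lambda'(\omega)\).
\end{proof}

\section{Fano varieties which are not separably uniruled}\label{sec:fano}

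\subsection{The construction}

Throughout this section, we fix a system \((N;e_1,\dots,e_m)\) with
\(m\geq 2\) and \(p\nmid N\), and a multiple \(q\) of \(p\) with
\(N<q<4N/3\). We put
\[
  D=4N,\qquad r=D-3q,\qquad n=2m+1 .
\]
Then \(0<r<N\). We take \(A=k\) and the variables
\(x_1,x_1',\dots,x_m,x_m',u,y,t\), with weights
\[
  \wt x_i=\wt x_i'=\frac{2N}{e_i},\qquad \wt u=\wt y=1,\qquad \wt t=3 .
\]
As \(\sum_i\wt x_i=2N-2\), the sum of all the weights is \(D+1\).

Let \(\mathcal W\) be the set of the \(n\) variables \(x_i,x_i',u\). For
\(z\in\mathcal W\), put \(e_z=D/\wt z\). This integer is at least \(4\)
and prime to \(p\). Put \(j_z=1\) if \(p\nmid e_z-1\), and \(j_z=2\)
otherwise. We define
\[
  F\coloneqq\sum_{z\in\mathcal W}
  \bigl(z^{e_z}+z^{j_z}y^{D-j_z\wt z}\bigr)+t^qy^r .
\]
For \(z\in\mathcal W\), we have
\begin{equation}\label{eq:derivatives}
  F_z|_{y=0}=e_zz^{e_z-1},\qquad
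  F_z|_{y=1}=z^{j_z-1}\bigl(e_zz^{e_z-j_z}+j_z\bigr).
\end{equation}
By the choice of \(j_z\), the last polynomial has only simple roots.

We use the notation of Section~\ref{sec:setup}. The locus
\(Z=\{u=y=0\}\) has codimension two in \(X\). Let \(C\subset X_y\) be the
finite set where \(F_z=0\) for all \(z\in\mathcal W\), and put
\(B=Z\cup C\).

\begin{lemma}\label{lem:ufd}
The ring \(R\) is a UFD, and \(X\setminus B\) is smooth. In particular,
\(X\) is a \(\Q\)-factorial Fano variety of dimension \(n\) and Picard
number one.
\end{lemma}

\begin{proof}
By \eqref{eq:derivatives}, the singular locus of \(\widehat X\) lies in
the union of the \(t\)-axis and the orbits over \(C\). Hence
\(X\setminus B\) is smooth, and the singular locus of \(\widehat X\) has
codimension at least \(n\geq 5\). The connected hypersurface
\(\widehat X\) is therefore normal and irreducible.

By Grothendieck's theorem, a local complete intersection ring which is
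regular in codimension three is a UFD \cite[XI, Corollaire~3.14]{SGA2}.
The class group of the positively graded normal domain \(R\) equals that
of its local ring at the vertex \cite[Section~10]{Fos}. Thus \(R\) is a
UFD, and Lemma~\ref{lem:index} gives the last assertion.
\end{proof}

Since \(p\) divides \(q\), we have \(F_t=0\). Hence \(\partial_t\) is a
vector field on \(\widehat X\), and we can define the \((n-1)\)-form
\[
  \eta\coloneqq\iota_{\partial_t}\omega .
\]
It has weight \(-2\), satisfies \(\iota_\xi\eta=0\), and is regular on the
smooth locus of \(\widehat X\). On the chart \(y=1\), for each
\(z_0\in\mathcal W\) we have
\begin{equation}\label{eq:chart}
  \eta=\pm\frac1{F_{z_0}}\bigwedge_{z\in\mathcal W\setminus\{z_0\}}dz,
  \qquad \omega=\pm\,\eta\wedge dt .
\end{equation}
In particular, \(\eta\neq 0\). The proof of \eqref{eq:omega}, with the
factor \(dt\) removed from \eqref{eq:residue}, gives
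\begin{equation}\label{eq:eta}
  \lambda'(\eta)\geq\sum_{z\neq t}v'(z)-v'(z_0F_{z_0})
  \qquad(z_0\in\mathcal W).
\end{equation}

\subsection{Estimates along the singularities}

\begin{proposition}\label{prop:estimate}
In Notation~\ref{not:val}, suppose that the center of \(v\) is contained
in \(B\). Then \(\lambda'(\eta)\geq 1\) and \(\lambda'(\omega)>1\).
\end{proposition}

\begin{proof}
Let \(o\in Z\) be the point where all the variables except \(t\) vanish.
We distinguish three cases.

\emph{Case 1: the center lies in \(Z\) and is not \(o\).} Some \(z_0\)
among the \(x_i\) and \(x_i'\) has \(v'(z_0)=0\). Since \(v'(y)>0\), we
get \(v'(z_0F_{z_0})=0\). Since \(\wt z_0\) divides \(2N\) and
\(v(z_0)=\mu\wt z_0\), we also have \(2N\mu\in\Z\). Put
\[
  a=\min\{v'(u),v'(y)\},\qquad
  T=a+\sum_{i=1}^m\min\{v'(x_i),v'(x_i')\}.
\]
Then \(T\geq a>0\). Modulo \(\Z\), we have
\[
  a\equiv-\mu,\qquad T\equiv-(2N-1)\mu\equiv\mu .
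\]
Thus \(T+a\) is a positive integer, and hence \(2T\geq 1\). By
\eqref{eq:eta} and \eqref{eq:omega},
\[
  \lambda'(\eta)\geq 2T\geq 1,\qquad \lambda'(\omega)\geq 2T+v'(t).
\]
If \(v'(t)>0\), we are done. If \(v'(t)=0\), then \(3\mu\in\Z\). It
follows that \(3T\in\Z\), and so \(2T\geq 4/3\).

\emph{Case 2: the center is \(o\).} Here \(v'(t)=0\), so that
\(3\mu\in\Z\), and \(v'\) is positive on the other variables. Put
\[
  c=\min\bigl(\{e_zv'(z)\mid z\in\mathcal W\}\cup\{r\,v'(y)\}\bigr)>0 .
\]
Since \(r<D\), the mixed terms of \(F\) satisfy
\[
  v'\bigl(z^{j_z}y^{D-j_z\wt z}\bigr)\geq
  c\,\frac{j_z}{e_z}+c\Bigl(1-\frac{j_z}{e_z}\Bigr)\frac Dr>c .
\]
As \(F=0\) in \(L\), at least two terms of \(F\) have the minimal value
\(c\). Hence \(e_{z_0}v'(z_0)=c\) for some \(z_0\in\mathcal W\), and then
\(v'(z_0F_{z_0})=c\). Consider the Laurent monomial
\[
  G=y\,z_0^{-e_{z_0}}\prod_{i=1}^m x_ix_i' .
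\]
Its weight is \(-3\), so \(v'(G)\) is an integer. Moreover,
\[
  v'(G)\geq\frac cr-c+\sum_{i=1}^m\frac{2c}{2e_i}
  =c\Bigl(\frac1r-\frac1N\Bigr)>0 .
\]
The right hand sides of \eqref{eq:eta} and \eqref{eq:omega} both equal
\(v'(G)+v'(u)\), which is therefore greater than one.

\emph{Case 3: the center is a point \(P\in C\).} We use the lift with
\(y=1\), for which \(\mu=0\). Choose \(z_0\in\mathcal W\) minimizing
\(c=v(z_0-z_0(P))\). Then \(c\geq 1\). Since \(z_0(P)\) is a simple root
of \(F_{z_0}|_{y=1}\), we have \(v(F_{z_0})=c\). For \(z\in\mathcal W\),
we have \(\lambda(dz)\geq v(z-z(P))\geq c\). Similarly,
\(\lambda(dt)\geq 1\). By \eqref{eq:chart},
\[
  \lambda(\eta)\geq(n-2)c\geq 1,\qquad
  \lambda(\omega)\geq(n-2)c+1>1 .\qedhere
\]
\end{proof}

\subsection{Consequences}

\begin{theorem}\label{thm:fano}
The Fano variety \(X\) is terminal and not separably uniruled. The nonzero
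\((n-1)\)-form \(y^2\eta\) is regular on every smooth variety birational
to \(X\).
\end{theorem}

\begin{proof}
An exceptional divisor centered in \(B\) has log discrepancy greater than
one, by Lemma~\ref{lem:discrep} and Proposition~\ref{prop:estimate}. Since
\(X\setminus B\) is smooth, \(X\) is terminal.

Let \(s\in R\) be homogeneous of degree \(2j>0\). Then
\(s\,\eta^{\otimes j}\) has weight zero, so it defines a section of
\((\Omega^{n-1})^{\otimes j}\) on \(X\setminus B\). We claim that its
pullback by any dominant rational map \(Y\dashrightarrow X\) from a smooth
variety is regular on \(Y\).

It is enough to check this along each prime divisor \(E\subset Y\). The
valuation \(v=\ord_E\) has a center on \(X\), since \(X\) is proper. We
may assume that the center lies in \(B\) and that the pullback of \(\eta\)
is nonzero. Write this pullback as \(\varpi^{\lambda(\eta)-1}\eta_0\).
Then \(\lambda(\eta_0)=1\), so \(\eta_0\) is regular along \(E\). By
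Proposition~\ref{prop:estimate},
\[
  v\bigl(s\,\varpi^{j(\lambda(\eta)-1)}\bigr)
  \geq 2j\mu+j(\lambda(\eta)-1)=j(\lambda'(\eta)-1)\geq 0 .
\]
This proves the claim. The case \(s=y^2\) gives the assertion on
\(y^2\eta\).

Now suppose that \(M\times\PP^1\dashrightarrow X\) is dominant and
separable, with \(\dim M=n-1\). We may assume that \(M\) is smooth. By
separability, the pullback of \(s\,\eta^{\otimes j}\) is nonzero whenever
\(s\neq 0\), and by the claim it is regular. Positive powers of
\(\Omega_{\PP^1}\) have no nonzero sections. Hence every global section of
\((\Omega^{n-1}_{M\times\PP^1})^{\otimes j}\) is pulled back from \(M\).
It follows that \(s/s'\in k(M)\) for all nonzero \(s,s'\in R\) of the same
positive even degree. These ratios generate \(k(X)\). Thus
\(k(X)\subset k(M)\), which contradicts \(\dim M<n\).
\end{proof}

To deduce Theorem~\ref{thm:A}, take the system of
Lemma~\ref{lem:systems}(1). The interval \((N,4N/3)\) has length greater
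than \(p\), so it contains a multiple \(q\) of \(p\). The dimension is
\(n=2m+1\leq 2\ell(p)+7\). With the same choice, the next result gives
Corollary~\ref{cor:C}.

\begin{corollary}\label{cor:cone}
The factorial hypersurface \(\widehat X\) is canonical. The \(n\)-form
\(\theta=\iota_{\partial_t}\widehat\omega\) is regular on its smooth
locus, and has a pole of order three along a divisor over the vertex.
\end{corollary}

\begin{proof}
Let \(v\) be a divisorial valuation of \(L=k(\widehat X)\) centered in the
singular locus of \(\widehat X\). We apply Notation~\ref{not:val} with the
tautological lift, so that \(\mu\geq 0\). Since
\(\widehat\omega=(dy/y)\wedge\omega\), the log discrepancy of \(v\)
satisfies
\[
  \lambda(\widehat\omega)\geq\lambda(\omega)=\lambda'(\omega)+\mu .
\]
If the center of \(v\) on \(X\) lies in \(B\), the right hand side is
positive by Proposition~\ref{prop:estimate}. Otherwise the center on
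\(\widehat X\) is the vertex, so \(\mu>0\). In this case \(v'(w)=0\) for
some \(w\in\{u,y\}\). The form \(\omega/w\) is regular at the generic
point of the center on \(X\), whence \(\lambda'(\omega)\geq 0\). In both
cases the integer \(\lambda(\widehat\omega)\) is positive. Thus
\(\widehat X\) is canonical.

The \(\Gm\)-action extends the open immersion
\(X_y\times\Gm\to\widehat X\) to a birational morphism
\(X_y\times\A^1\to\widehat X\), where \(y\) is the coordinate of \(\A^1\).
It contracts \(X_y\times\{0\}\) to the vertex. We have
\[
  \theta=-\frac{dy}y\wedge\eta=-\frac{dy}{y^3}\wedge(y^2\eta),
\]
and \(y^2\eta\) is a nonzero form pulled back from \(X_y\). Hence
\(\theta\) has a pole of order three along \(X_y\times\{0\}\).
\end{proof}

\section{Mori fiber spaces without log canonical fibers}\label{sec:mfs}

\subsection{The construction}

Throughout this section, we fix a system \((N;e_1,\dots,e_m)\) with
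\(m\geq 3\) and \(N<p<2N\). Every \(e_i\) is less than \(p\), hence prime
to \(p\). We put
\[
  D=2N,\qquad r=D-p,\qquad n=m+1 .
\]
We take \(A=k[\alpha,\beta]\) and the variables \(x_1,\dots,x_m,u,y,t\),
with weights
\[
  \wt x_i=\frac{2N}{e_i},\qquad \wt u=\wt y=\wt t=1 .
\]
The sum of the weights is again \(D+1\). Let \(h(u,y,t)\) be a form of
degree \(r\) defining a smooth plane curve. When \(r=1\), we take \(h=y\).
We define
\[
  f\coloneqq\sum_{i=1}^m x_i^{e_i},\qquad
  g\coloneqq t^p+\alpha u^p+\beta y^p,\qquad
  F\coloneqq f+hg .
\]
We use the notation of Section~\ref{sec:setup}, and write
\(\pi\colon X\to S=\A^2\) for the projection. The locus \(Z=\{u=y=t=0\}\)
has codimension three in \(X\) and in each fiber.

\begin{lemma}\label{lem:ufd2}
The ring \(R\) is a UFD.
\end{lemma}

\begin{proof}
The polynomial \(F\) has degree one in \(\beta\), with leading coefficient
\(hy^p\). Its constant term is divisible by neither \(h\) nor \(y\), since
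it reduces to \(f\) modulo \((u,y,t)\). Hence \(R\) is a domain, and
\(R[1/(hy)]\) is a localization of a polynomial ring. By Nagata's
criterion \cite[Theorem~20.2]{Mat}, it remains to show that \(h\) and
\(y\) are prime elements of \(R\).

The cone \(f=0\) has dimension \(m-1\geq 2\) and is smooth away from the
origin. It is thus normal, and \(f\) is irreducible. Since \(k\) is
algebraically closed,
\[
  R/(h)=A\otimes_k k[x_1,\dots,x_m]/(f)\otimes_k k[u,y,t]/(h)
\]
is a domain. This also settles the case of \(y\) when \(r=1\).

If \(r\geq 2\), then \(h(u,0,t)\neq 0\), and \(R/(y)\) is defined by
\(f+h(u,0,t)(t^p+\alpha u^p)\). This polynomial has degree one in
\(\alpha\). Its leading coefficient is a form in \(u\) and \(t\), and its
constant term reduces to \(f\) modulo \((u,t)\). The two are coprime, so
the polynomial is irreducible.
\end{proof}

\subsection{The total space}

\begin{proposition}\label{prop:total}
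The morphism \(\pi\colon X\to\A^2\) is a terminal Mori fiber space of
relative dimension \(n\).
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:index} and~\ref{lem:ufd2}, \(X\) is \(\Q\)-factorial,
\(-K_X\) is \(\pi\)-ample, and the relative Picard number is one. Since
\(R\) is normal and its irrelevant ideal has height at least two, we have
\(H^0(X,\mathcal O_X)=A\). It remains to show that every exceptional
divisorial valuation \(v\) over \(X\) has log discrepancy greater than
one.

Suppose first that the center of \(v\) lies in \(Z\). Then \(v'(x_i)=0\)
for some \(i\), and \(v'(x_iF_{x_i})=0\). The Laurent monomial
\(G=uy\,x_i^{-e_i}\prod_j x_j\) has weight zero, so \(v'(G)\) is an
integer. It is positive because \(v'(u)>0\). By Lemma~\ref{lem:discrep},
the log discrepancy is at least \(v'(G)+v'(t)>1\).

We next work on the charts \(X_w\) with \(w\in\{u,y,t\}\). On
\(\PP^2\times S\), the divisors \(h=0\) and \(g=0\) are smooth and meet
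transversally. Indeed, \(dg=u^p\,d\alpha+y^p\,d\beta\) does not vanish on
\(g=0\), while \(dh\) is a nonzero covector along \(\PP^2\) on \(h=0\). It
follows that the singular locus of \(X_w\) is contained in
\[
  x_1=\dots=x_m=h=g=0 .
\]
We may assume that the center of \(v\) lies in this locus. Near its
generic point, complete \(x_1,\dots,x_m,h,g\) to \'etale coordinates of
the ambient affine space by functions \(s_1,s_2\). In these coordinates
\(\partial F/\partial g=h\). Hence the canonical sheaf of \(X_w\) is
locally generated by
\[
  dx_1\wedge\dots\wedge dx_m\wedge\frac{dh}h\wedge ds_1\wedge ds_2 .
\]
By \eqref{eq:rules}, the log discrepancy is at least
\(\sum_i v(x_i)\geq m>1\).
\end{proof}

\subsection{The fibers}

\begin{theorem}\label{thm:mfs}
Every closed fiber of the terminal Mori fiber space
\(\pi\colon X\to\A^2\) is a normal Fano variety which is not log
canonical.
\end{theorem}

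\begin{proof}
Let \(X_0\) be the fiber over \((\alpha_0,\beta_0)\in k^2\), and put
\(l=t+\alpha_0^{1/p}u+\beta_0^{1/p}y\). Then \(X_0\) is defined by
\(f+hl^p=0\). Its affine cone has dimension \(n+1\geq 5\), and the
singular locus of this cone lies in the surface
\(x_1=\dots=x_m=hl=0\). Hence the cone is normal, and \(X_0\) is a normal
Fano variety by Lemma~\ref{lem:index}.

On the chart \(y=1\) we use the coordinates \(x_1,\dots,x_m,l,u\) of
\(\A^{m+2}\). By the choice of \(h\), the linear form \(l\) does not
divide \(h\). Therefore \(h_0(u)\coloneqq h|_{l=0}\) is a nonzero
polynomial.

Let \(c\) be the greatest common divisor of \(N\) and the numbers
\(pN/e_i\). Let \(\rho\colon W\to\A^{m+2}\) be the toric weighted blow-up
with the weights
\[
  \frac{pN}{c\,e_i}\ \text{on }x_i,\qquad
  \frac Nc\ \text{on }l,\qquad 0\ \text{on }u .
\]
Let \(E\) be the exceptional divisor and \(X_0'\) the strict transform of
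the chart of \(X_0\). The equation has weighted order \(pN/c\), with
initial form \(f+h_0(u)\,l^p\).

The zero scheme of this initial form in \(\Gm^{m+2}\) is nonempty. It is
smooth, because the derivative with respect to \(x_1\) has no zero there.
The dense torus orbit \(E^\circ\subset E\) is the quotient of
\(\Gm^{m+2}\) by a subtorus \(\Gm\), and \(W\) is smooth along
\(E^\circ\). Hence the scheme \(X_0'\cap E^\circ\) is a nonempty smooth
divisor in \(E^\circ\). Along it, \(X_0'\) is smooth and transversal to
\(E\).

The sum of the weights is \((p(N-1)+N)/c\). Subtracting \(pN/c\), we get
\[
  K_W+X_0'=\rho^*(K_{\A^{m+2}}+X_0)+\Bigl(\frac{N-p}c-1\Bigr)E .
\]
By adjunction, each component of \(X_0'\cap E^\circ\) is a divisor over
\(X_0\) with log discrepancy \((N-p)/c\). This number is negative, since
\(p>N\).
\end{proof}

With the system of Lemma~\ref{lem:systems}(2), we have
\(n=m+1\leq 2\ell(p)\). This proves the first assertion of
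Theorem~\ref{thm:B}. For the second, take the Sylvester system of length
\(n-1\). By Bertrand's postulate there is a prime \(p\) with
\(N_{n-1}<p<2N_{n-1}\), and \(N_{n-1}\geq 2^{2^{n-2}}\).

\begin{example}\label{ex:table}
The first Sylvester systems give Mori fiber spaces as in
Theorem~\ref{thm:mfs} for all primes in the following ranges.
\begin{center}
\begin{tabular}{clc}
\toprule
relative dimension & \((e_1,\dots,e_m)\) & characteristic\\
\midrule
\(4\) & \((2,3,7)\) & \(42<p<84\)\\
\(5\) & \((2,3,7,43)\) & \(1806<p<3612\)\\
\(6\) & \((2,3,7,43,1807)\) & \(3263442<p<6526884\)\\
\bottomrule
\end{tabular}
\end{center}
\end{example}

\end{document}
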